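\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\spn}{sp}

\title[Rota and Aharoni--Berger for two matroids]{Asymptotic versions of the Rota and Aharoni--Berger conjectures for intersections of two matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A_1,\dots,A_n$ be disjoint sets of size $n$, each independent in two matroids $\M$ and $\N$. We show that all but $O(n^{17/9})$ of their $n^2$ elements can be arranged in $n$ disjoint partial rainbow sets that are independent in both matroids. This is a common generalization of asymptotic forms of Rota's basis conjecture and of the Aharoni--Berger conjecture. The same method gives an asymptotic form of Kahn's basis conjecture. We also show that if the sets have size $n+Cn^{22/23}$, then they have a full rainbow set that is independent in both matroids.
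\end{abstract}

\maketitle

\section{Introduction}

A \textit{partial rainbow set} of $A_1,\dots,A_n$ is obtained by picking at most one element from each $A_i$. It is \textit{full} if it has size $n$. Given two matroids on the same ground set, we call a set \textit{common independent} if it is independent in both. For example, the matchings of a bipartite graph are the common independent sets of two partition matroids, one for each side. Our starting point is the following pair of conjectures.

\begin{conjecture}[Aharoni--Berger, see \cite{AB,AKZ}]\label{conj:AB}\leavevmode
\begin{enumerate}
\item Any $n$ matchings of size $n+1$ in a bipartite graph have a full rainbow matching.
\item Any $n$ common independent sets of size $n$ in two matroids have a common independent partial rainbow set of size $n-1$.
\end{enumerate}
\end{conjecture}

Either part would give a partial transversal of size $n-1$ in every Latin square of order $n$, as in the Ryser--Brualdi--Stein conjecture.

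Exact results are available when there are about twice as many sets. Extending a theorem of Drisko \cite{Drisko}, Kotlar and Ziv \cite{KZ} proved that $2n-1$ common independent sets of size $n$ have a common independent partial rainbow set of size $n$. Berger and McGinnis \cite{BM} showed that the $i$th set only needs to have size $\min(i,n)$. With $n$ sets, the general results are asymptotic.

\begin{theorem}[Aharoni--Kotlar--Ziv \cite{AKZ}]\label{thm:AKZ}
Any $n$ common independent sets of size $n$ have a common independent partial rainbow set of size at least $n-\sqrt n$.
\end{theorem}

\begin{theorem}[Pokrovskiy \cite{PokAB}]\label{thm:PokAB}
Any $n$ matchings of size $n+o(n)$ in a bipartite graph have a full rainbow matching.
\end{theorem}

Munh\'a Correia, Pokrovskiy and Sudakov \cite{MPS} reduced the error term in Theorem \ref{thm:PokAB} to $O(n^{3/4})$.

For a single matroid one expects many disjoint rainbow sets.

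\begin{conjecture}[Rota, see \cite{HR}]\label{conj:Rota}
The union of $n$ disjoint bases of a matroid of rank $n$ can be partitioned into $n$ rainbow bases.
\end{conjecture}

\begin{theorem}[Pokrovskiy \cite{PokRota}]\label{thm:PokRota}
Any $n$ disjoint bases of a matroid of rank $n$ have $n-o(n)$ disjoint independent partial rainbow sets of size $n-o(n)$.
\end{theorem}

Montgomery and Sauermann \cite{MS} strengthened this to $n-o(n)$ disjoint rainbow bases, and also proved a covering version.

Our main theorem extends Theorem \ref{thm:PokRota} from one matroid to two.

\begin{theorem}[Main theorem]\label{thm:main}
Let $A_1,\dots,A_n$ be disjoint sets of size $n$ that are common independent in two matroids $\M$ and $\N$. Then there are $n$ disjoint common independent partial rainbow sets of total size at least $n^2-O(n^{17/9})$.
\end{theorem}

All but $O(n^{17/18})$ of these sets have size at least $n-n^{17/18}$. Taking $\N=\M$ therefore gives Theorem \ref{thm:PokRota} with a polynomial error term. In the setting of Theorem \ref{thm:AKZ}, we get a decomposition of almost all the elements into almost full rainbow sets, in place of one such set. Some loss is unavoidable, since the addition table of $\mathbb Z_n$ has no full transversal when $n$ is even.

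Rainbow sets are the independent sets of a partition matroid, so Conjecture \ref{conj:Rota} is a problem on coloring the intersection of two matroids. Such problems are treated in \cite{AMPSZ}. Theorem \ref{thm:main} concerns three matroids, where general results lose a constant factor: the bound in \cite{ABJKZ} gives a cover by $3n-2$ sets. For Latin squares, Theorem \ref{thm:main} with error $o(n^2)$ follows from the nibble method \cite{PS}. That method needs small codegrees, whereas our $A_i$ may be parallel copies of just a few sets.

Our proof also applies to a well-known strengthening of Conjecture \ref{conj:Rota}.

\begin{conjecture}[Kahn, see \cite{HR}]\label{conj:Kahn}
Given an $n\times n$ array of bases of an $n$-dimensional vector space, one can choose a vector from each basis so that every row and every column of the chosen vectors is a basis.
\end{conjecture}

Buci\'c, Kwan, Pokrovskiy and Sudakov \cite{BKPS} showed that $(1/2-o(1))n$ rows can be filled. We fill almost all the cells, even if each row and column has its own matroid.

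\begin{theorem}\label{thm:Kahn}
Let $\M_1,\dots,\M_n,\N_1,\dots,\N_n$ be matroids on the same ground set. For $1\le i,j\le n$ let $B_{ij}$ be a set of size $n$ that is independent in $\M_i$ and in $\N_j$. Then one can choose $b_{ij}\in B_{ij}$ for all but $O(n^{11/6})$ pairs $(i,j)$, so that the choices in row $i$ are distinct and independent in $\M_i$, and those in column $j$ are distinct and independent in $\N_j$.
\end{theorem}

Our last result extends Theorem \ref{thm:PokAB} to two arbitrary matroids, with a polynomial error term. We know of no published bound in this generality below the greedy bound $2n-1$.

\begin{theorem}\label{thm:full}
There is a constant $C$ such that any $n$ common independent sets of size at least $n+Cn^{22/23}$ in two matroids have a common independent full rainbow set.
\end{theorem}

We do not prove the conjectures above in their exact form, and we have not optimized the exponents.

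\section{Preliminaries}\label{sec:prelim}

We write $\rho_\M$ and $\spn_\M$ for rank and span in $\M$, and put $\rho_\M(X\mid Y)=\rho_\M(X\cup Y)-\rho_\M(Y)$. A set $X$ is \textit{$\M$-independent over} $Y$ if $\rho_\M(X\mid Y)=|X|$. In that case, for every set $Z$, at most $|Z|$ elements of $X$ lie in $\spn_\M(Y\cup Z)$. We use this fact repeatedly. If $S$ is independent and spans $g$, the \textit{support} of $g$ is the minimal subset of $S$ that spans it. For every $f$ in the support, $S+g-f$ is independent.

By passing to parallel copies we may assume that $A_1,\dots,A_n$ are disjoint and that their union is the ground set $V$. The elements of $A_c$ are said to have \textit{color} $c$, and a set is \textit{rainbow} if its colors are distinct.

We write $\|\cdot\|$ for the $\ell_1$-norm, $\one_X$ for the indicator vector of $X$, and $z(X)=\sum_{e\in X}z(e)$. Let $P(\M)$ be the convex hull of the indicator vectors of the independent sets of $\M$.

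\begin{theorem}[Edmonds \cite{Edmonds}, Frank \cite{Frank}]\label{thm:Edmonds}
Let $\M$ and $\N$ be matroids on $V$.
\begin{enumerate}
\item For $z\ge0$, the maximum of $\|y\|$ over $y\in P(\M)$ with $y\le z$ is $\|z\|-\max_{F\subseteq V}(z(F)-\rho_\M(F))$.
\item $P(\M)\cap P(\N)$ is the convex hull of the indicator vectors of the common independent sets.
\item If $S$ is a common independent set of maximum weight for $w:V\to\mathbb R$, then $w=w_\M+w_\N$, where $S$ has maximum $w_\M$-weight in $\M$ and maximum $w_\N$-weight in $\N$.
\end{enumerate}
\end{theorem}

The next lemma is a weighted form of the argument behind Theorem \ref{thm:AKZ}, which goes back to Woolbright \cite{Woolbright} and to Brouwer, de Vries and Wieringa \cite{BVW}. A weighted argument of this kind for paths in networks appears in \cite{ABr}.

Fix a common independent set $S$ and a new symbol $*$. Let $C_\M(g)$ be the support of $g$ if $g\in\spn_\M(S)$, and let $C_\M(g)=\{*\}$ otherwise. Define $C_\N(g)$ in the same way. All functions take the value $0$ at $*$.

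\begin{lemma}\label{lem:weighted}
Let $G_1,\dots,G_k\subseteq V$ and $w:V\to\mathbb R$. Suppose that for every partial rainbow set $G$ of $G_1,\dots,G_k$, the set $S$ has maximum weight among the common independent subsets of $S\cup G$. Then there are functions $w=\pi_0\ge\pi_1\ge\dots\ge\pi_k\ge0$ on $S$, integer valued if $w$ is, such that
\begin{equation}\label{eq:dual}
w(g)\le\pi_{i-1}(f')+w(f)-\pi_i(f)\qquad\text{for all }g\in G_i,\ f'\in C_\M(g),\ f\in C_\N(g).
\end{equation}
\end{lemma}

\begin{proof}
A \textit{walk} is a sequence $f_0,g_1,f_1,\dots,g_t,f_t$ with $t\ge0$, $f_s\in S\cup\{*\}$, $f_{s-1}\in C_\M(g_s)$ and $f_s\in C_\N(g_s)$, in which the $g_s$ are taken from sets $G_i\sm S$ with increasing indices. Its \textit{cost} is $\sum w(f_s)-\sum w(g_s)$.

Every walk has nonnegative cost. Indeed, apply Theorem \ref{thm:Edmonds}(3) to $S\cup\{g_1,\dots,g_t\}$. Then $w_\M$ and $w_\N$ are nonnegative on $S$, and we have $w_\M(g_s)\le w_\M(f_{s-1})$ and $w_\N(g_s)\le w_\N(f_s)$. Summing these inequalities proves the claim.

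For $f\in S$, let $\pi_i(f)$ be the minimum cost of a walk that ends at $f$ and uses only $G_1,\dots,G_i$. For $g\notin S$, extend a walk of cost $\pi_{i-1}(f')$ ending at $f'$ by $g,f$. This gives \eqref{eq:dual}, by the definition of $\pi_i$ if $f\in S$, and by the claim if $f=*$. For $g\in S$ we have $f=f'=g$, and \eqref{eq:dual} follows from $\pi_{i-1}\ge\pi_i$.
\end{proof}

An \textit{augmentation} of $S$ from $G_1,\dots,G_k$ is a common independent set of size $|S|+1$ contained in $S\cup G$, where $G$ is a partial rainbow set of $G_1,\dots,G_k$.

\begin{corollary}\label{cor:aug}\leavevmode
\begin{enumerate}
\item In the setting of Lemma \ref{lem:weighted}, if the $G_i$ are common independent, then $\sum_iw(G_i)\le(k+1)w(S)$.
\item If $G_1,\dots,G_k$ are common independent sets of size at least $|S|+s$, and $ks>|S|$, then $S$ has an augmentation from them.
\item Let $S_0\subseteq S$, and suppose that no augmentation of $S$ from $G_1,\dots,G_k$ contains $S_0$. Then there are sets $\emptyset=Z_0\subseteq\dots\subseteq Z_k\subseteq S\sm S_0$ such that $G_i\subseteq\spn_\M(S\sm Z_{i-1})\cup\spn_\N(S_0\cup Z_i)$ for all $i$.
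\end{enumerate}
\end{corollary}

\begin{proof}
(1) Let $\pi\ge0$ be a function on $S$, and let $t\ge0$. The elements $g\in G_i$ with $\min_{C_\M(g)}\pi>t$ are spanned by $\{f:\pi(f)>t\}$, so they are no more numerous than this set. Integrating over $t$ gives $\sum_{g\in G_i}\min_{C_\M(g)}\pi\le\pi(S)$, and the same holds for $\N$. By \eqref{eq:dual} we get $w(G_i)\le\pi_{i-1}(S)+w(S)-\pi_i(S)$. Now sum over $i$.

(2) Apply (1) with $w\equiv1$.

(3) Contract $S_0$ in both matroids, apply Lemma \ref{lem:weighted} with $w\equiv1$, and let $Z_i=\{f\in S\sm S_0:\pi_i(f)=0\}$. If $g\in G_i\sm\spn_\M(S\sm Z_{i-1})$, we can take $f'$ with $\pi_{i-1}(f')=0$ in \eqref{eq:dual}, and this forces $C_\N(g)\subseteq Z_i$.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:Kahn}}

Augmenting a rainbow set requires unused elements of unused colors, and these may be badly distributed. We therefore keep a pool of unused resources, and maximize the size of the solution minus a convex penalty that measures how far the pool is from uniform.

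Throughout this section $L\ge5$ is an integer and $\gamma=1/L$. Call a function $\Phi$ \textit{$\xi$-smooth} if for every point $u$ of its domain there is a vector $p$, the \textit{price vector} at $u$, such that
\begin{equation}\label{eq:smooth}
0\le\Phi(u')-\Phi(u)+\langle p,u'-u\rangle\le\xi\|u'-u\|^2\qquad\text{for all }u'.
\end{equation}
The constants $\xi$ add when functions are added.

Let $\M^*$ and $\N^*$ be matroids on a set $E$, and let $W$ be a finite set of \textit{items} with $|W|\ge\rho_{\M^*}(E)$. Each $e\in E$ \textit{uses} one or two items. A set is \textit{feasible} if it is common independent and no two of its elements use the same item.

\begin{lemma}\label{lem:round}
Let $\Phi:[0,1]^W\to\mathbb R$ be $\xi$-smooth and let $t$ be real. Suppose that for every $U\subseteq W$ there are $y_1,\dots,y_L\in P(\M^*)\cap P(\N^*)$, with average $y$, such that:
\begin{enumerate}
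\item[(a)] the items used by elements with $y_s(e)>0$ lie in $U$, and are different for different $s$;
\item[(b)] for every item, the elements using it have total $y$-weight at most $L-1$;
\item[(c)] $\|y\|\ge t-L\Phi(\one_U)$.
\end{enumerate}
Then there is a feasible set of size at least $t-L\Phi(\gamma\one_W)-(\gamma+110L^2\xi)|W|$.
\end{lemma}

\begin{proof}
Choose a feasible set $S$ and a set $U$ of items not used by $S$ so as to maximize $|S|-\Phi(\one_U)$. Let $p$ be the price vector at $\one_U$, and let $p_v^+=\max(p_v,0)$. Removing one item from $U$, or adding one, shows that
\begin{equation}\label{eq:flip}
p_v\ge-\xi\ \text{ for }v\in U,\qquad p_v\le\xi\ \text{ for }v\notin U\text{ not used by }S.
\end{equation}
Let $w_0(e)=1-\sum_{v}p_v^+$, where $v$ runs over the items used by $e$. Put $\sigma=36L^2\xi$. Let $w=w_0+\sigma$ on $S$ and $w=w_0-\sigma$ elsewhere. Take $y_1,\dots,y_L$ for this $U$, and put $E_s=\{e:y_s(e)>0\}$. By (a), these sets are disjoint from $S$.

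We claim that $S$ has maximum $w$-weight in $S\cup G$ for every partial rainbow set $G$ of $E_1,\dots,E_L$. Let $S'\subseteq S\cup G$ be common independent. By (a), it is feasible. Suppose first that $|S\sm S'|\le2L$. Form $U'$ from $U$ by deleting the items used by $S'\sm S$ and adding the items of positive price used by $S\sm S'$. At most $6L$ items change, so \eqref{eq:smooth} and the choice of $(S,U)$ give $w_0(S')\le w_0(S)+\sigma$. Hence $w(S')\le w(S)$. In particular, $w\ge0$ on $S$. An arbitrary $S'$ can be extended by elements of $S$ to a common independent set that omits at most $2|G|\le 2L$ elements of $S$. This does not decrease its weight, and the claim follows.

By Theorem \ref{thm:Edmonds}(2) and Corollary \ref{cor:aug}(1), we have $\langle w,y\rangle\le(1+\gamma)w(S)$. Since $w_0\le1$ and $|S|,\|y\|\le|W|$, it follows that
\[
\langle w_0,y\rangle\le w_0(S)+(\gamma+3\sigma)|W|.
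\]
By (a), (b) and \eqref{eq:flip},
\[
\langle w_0,y\rangle\ge\|y\|-(L-1)\sum_{v\in U}(p_v+\xi),\qquad w_0(S)\le|S|-\sum_{v\notin U}(p_v-\xi).
\]
Combining the three inequalities, we obtain
\[
|S|\ge\|y\|+L\langle p,\gamma\one_W-\one_U\rangle-(\gamma+3\sigma+L\xi)|W|.
\]
The inner product is at least $\Phi(\one_U)-\Phi(\gamma\one_W)$ by \eqref{eq:smooth}, and (c) completes the proof.
\end{proof}

We first give the simpler application. In both applications we use the inequality
\begin{equation}\label{eq:abs}
|x|\le\gamma h+x^2/(\gamma h)\qquad(h>0).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:Kahn}]
We may assume that $n$ is large. Let $L=\lfloor n^{1/6}\rfloor$. After discarding fewer than $L^2$ rows and columns and shrinking the sets, we may assume that $h=n/L^2$ is an integer. Truncate all the matroids to rank $n$.

Let $E$ be the disjoint union of the $B_{ij}$. Let $\M^*$ be the direct sum of the matroids induced by the $\M_i$ on the rows, and define $\N^*$ likewise for the columns. The items are the cells $(i,j)$, and each element uses its own cell.

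Divide the cells into $L$ classes according to $i+j$ modulo $L$. For $u\in[0,1]^W$, let $D(u)=\sum_X(u(X)-h)^2$, where $X$ runs over the intersections of a class with a row or a column. The function $\Phi=L^3D/n$ is $(2L^3/n)$-smooth, and $\Phi(\gamma\one_W)=0$.

Given $U$, delete cells from it until each $X$ contains at most $h$ of them. By \eqref{eq:abs}, this can be done leaving a set $U'$ with
\[
|U'|\ge Lnh-\sum_X\big||U\cap X|-h\big|\ge(1-2\gamma)\gamma n^2-\Phi(\one_U).
\]
Let $y_s$ be $(1-\gamma)/h$ on the elements in the cells of $U'$ of class $s$, and $0$ elsewhere. Each row and column has at most $h$ such cells, so $y_s\in P(\M^*)\cap P(\N^*)$. Each cell of $U'$ has $y$-weight $\gamma(1-\gamma)n/h=L-1$. Thus (a), (b) and (c) hold with $t=(1-3\gamma)n^2$, and Lemma \ref{lem:round} gives a feasible set of size $n^2-O(n^2/L)$.
\end{proof}

For Theorem \ref{thm:main}, the unused elements must also be well distributed in the two matroids. For $z\in\mathbb R_{\ge0}^V$, define
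\[
g_\M(z)=L\int_{1-\gamma}^1\max_{F\subseteq V}\big(z(F)-\lambda\rho_\M(F)\big)\,d\lambda.
\]
The proof of the next lemma uses the nesting of maximizers that underlies the principal partition of a matroid.

\begin{lemma}\label{lem:smooth}
The function $g_\M$ is $L$-smooth, with price vectors in $[-1,0]^V$. For every $z\ge0$ there is $y\le z$ in $P(\M)\cap P(\N)$ with $\|y\|\ge\|z\|-g_\M(z)-g_\N(z)$.
\end{lemma}

\begin{proof}
For each $\lambda>0$, choose a flat $F_\lambda(z)$ that maximizes $z(F)-\lambda\rho_\M(F)$. We claim that
\[
F_{\lambda'}(z')\subseteq F_\lambda(z)\qquad\text{whenever }\lambda'>\lambda+\|z'-z\|.
\]
Write $F=F_\lambda(z)$ and $F'=F_{\lambda'}(z')$, and suppose that $d=\rho_\M(F'\mid F)\ge1$. Comparing $F$ with $F\cup F'$ gives $z(F'\sm F)\le\lambda d$. Comparing $F'$ with $F\cap F'$ and using submodularity gives $z'(F'\sm F)\ge\lambda'd$. Hence $\|z'-z\|\ge\lambda'-\lambda$, a contradiction.

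Let $q_e(z)\in[0,1]$ be $L$ times the length of the interval $\{\lambda\in[1-\gamma,1]:e\in F_\lambda(z)\}$. The claim gives $|q_e(z')-q_e(z)|\le L\|z'-z\|$. From the definition of $g_\M$ we have
\[
\langle q(z),z'-z\rangle\le g_\M(z')-g_\M(z)\le\langle q(z'),z'-z\rangle.
\]
So \eqref{eq:smooth} holds with $p=-q(z)$ and $\xi=L$.

By Theorem \ref{thm:Edmonds}(1), there is $y_\M\le z$ in $P(\M)$ with $\|z-y_\M\|\le g_\M(z)$, and similarly there is $y_\N$. Let $y$ be their coordinatewise minimum.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $n$ is large. Let $L=\lfloor n^{1/9}\rfloor$. As before, we may assume that $h=n/L^2$ is an integer and that both matroids have rank $n$.

Let $E=V\times[n]$, and let $\M^*$ and $\N^*$ be the direct sums of $n$ copies of $\M$ and of $\N$. The items are the elements of $V$ and the \textit{cells} $(c,j)\in[n]^2$. If $e$ has color $c$, then $(e,j)$ uses $e$ and $(c,j)$. A feasible set is then the same as a list of $n$ disjoint common independent partial rainbow sets.

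\textit{The penalty.} Divide the colors into classes $K_1,\dots,K_L$ of size $n/L$. For $u\in[0,1]^W$, put
\[
D(u)=\sum_c\big(u(A_c)-\gamma n\big)^2+\sum_c\Big(\sum_ju(c,j)-\gamma n\Big)^2+\sum_{s,j}\Big(\sum_{c\in K_s}u(c,j)-h\Big)^2.
\]
This function is $2$-smooth and vanishes at $\gamma\one_W$. Let $\kappa=(1-2\gamma)/(\gamma h)\le L^3/n$. For a set $H$ of at most $h$ colors, let $z_H(u)\in\mathbb R^V$ equal $\kappa u$ on $\bigcup_{c\in H}A_c$ and $0$ elsewhere. We call the functions $g_\M(z_H(u))$ and $g_\N(z_H(u))$ the \textit{tests}, and put
\[
\Gamma(u)=\gamma\ln\sum_{\text{tests }g}e^{Lg(u)},\qquad\Phi=\frac{L^4}{n}D+2\gamma n\,\Gamma.
\]
Every test is at most $\Gamma$. Since the $A_c$ are independent, $z_H(\gamma\one_W)$ lies in $(1-2\gamma)(P(\M)\cap P(\N))$, so all tests vanish at $\gamma\one_W$. There are at most $2^{n+1}$ tests, and therefore $L\Phi(\gamma\one_W)=O(n^2/L)$.

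By Lemma \ref{lem:smooth}, each test $g$ is $L\kappa^2$-smooth, and its price vector $p_g$ at $u$ has entries of absolute value at most $\kappa$. Choose $g$ at random with probability proportional to $e^{Lg(u)}$. Then
\[
\Gamma(u')-\Gamma(u)=\gamma\ln\mathbb E\,e^{L(g(u')-g(u))}.
\]
The variable $X=-\langle p_g,u'-u\rangle$ satisfies $|X|\le\kappa\|u'-u\|$. Jensen's inequality and Hoeffding's lemma give
\[
\mathbb EX\le\gamma\ln\mathbb E\,e^{LX}\le\mathbb EX+\tfrac12L\kappa^2\|u'-u\|^2.
\]
Hence $\Gamma$ is $2L\kappa^2$-smooth, with price vector $\mathbb E\,p_g$. It follows that $\Phi$ is $\xi$-smooth with $\xi=6L^6/n$.

\textit{The vectors $y_s$.} Let $U\subseteq W$ and $u=\one_U$. Call a color $c$ \textit{good} if both $u(A_c)$ and $\sum_ju(c,j)$ are within $\gamma^2n$ of $\gamma n$. For each $s$ and $j$, let $H_{sj}$ consist of as many good colors $c\in K_s$ with $(c,j)\in U$ as possible, subject to $|H_{sj}|\le h$. Each color that is not good contributes at least $\gamma^4n^2$ to the first two sums in $D(u)$, and affects at most $n$ of the sets $H_{sj}$. Applying \eqref{eq:abs} to the terms of the third sum, we get
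\begin{equation}\label{eq:H}
\sum_{s,j}|H_{sj}|\ge(1-\gamma)\gamma n^2-L^4D(u)/n.
\end{equation}

By Lemma \ref{lem:smooth}, there is $y_{sj}\le z_{H_{sj}}(u)$ in $P(\M)\cap P(\N)$ with
\[
\|y_{sj}\|\ge\kappa(1-\gamma)\gamma n|H_{sj}|-2\Gamma(u)\ge(1-3\gamma)L^2|H_{sj}|-2\Gamma(u).
\]
Put $y_s(e,j)=y_{sj}(e)$. Condition (a) holds because the classes $K_s$ are disjoint. Only good colors occur, so every item has $y$-weight at most $\gamma\kappa(1+\gamma)\gamma n\le L-1$, which is (b). Finally, \eqref{eq:H} gives
\[
\|y\|\ge(1-4\gamma)n^2-L^5D(u)/n-2n\Gamma(u)=(1-4\gamma)n^2-L\Phi(u),
\]
which is (c). Since $|W|=2n^2$ and $L^2\xi=O(1/L)$, Lemma \ref{lem:round} gives a feasible set of size $n^2-O(n^2/L)$.
\end{proof}

\section{Proof of Theorem \ref{thm:full}}

The argument of \cite{MPS} reserves random vertices of the graph and uses them to insert the last few colors. In a general matroid, an augmentation can change the circuits on which such a reservation depends. We therefore first construct a small set within which all the necessary augmentations can be made, and choose the reserved elements afterwards.

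Small values of $n$ are covered by the greedy bound, so assume that $n$ is large and $|A_c|=n+a$ for all $c$, where $a=\lceil n^{22/23}\rceil$. Put
\[
k=\lceil4n/a\rceil,\qquad b=32k^2,\qquad h=1000k^4,\qquad T=64k^2h,\qquad m=640k^3T.
\]
Then $T=\Theta(k^6)$, $m=\Theta(k^9)$ and $a=\Theta(k^{22})$.

Let $R$ be a largest rainbow common independent set, and suppose that it is not full. By Corollary \ref{cor:aug}(2), it misses fewer than $k$ colors. We identify each element of $R$ with its color. Call a common independent set $S$ \textit{close} if $|S|\ge|R|$ and $|S\sm R|\le T$.

The first lemma holds in either of the two matroids.

\begin{lemma}\label{lem:reserve}
Let $U,Z\subseteq R$ with $|U|\le a/8$, and let $k^4\le t\le a/16$. Let $C_1,\dots,C_n\subseteq V\sm R$ be sets of size at least $a/2$, each independent over $Z$. Then there is $D\subseteq R\sm(U\cup Z)$ with $|D|\le8kt$ such that $\rho(C_c\mid S\sm D)\ge t$ for every $c$ and every close $S\supseteq R\sm U$.
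\end{lemma}

\begin{proof}
Extend $C_c\cup(Z\sm U)$ to a basis of $C_c\cup(R\sm U)$, and let $Y_c\subseteq R\sm(U\cup Z)$ be the set of omitted elements. If $|Y_c|<a/8$, then for any choice of $D$,
\[
\rho(C_c\mid S\sm D)\ge\rho(C_c\mid R\sm U)-|U|-T=|C_c|-|Y_c|-|U|-T\ge t.
\]
Put each element of $R\sm(U\cup Z)$ in $D$ independently with probability $16t/a$. By the inequalities of Markov and Chernoff, with positive probability $|D|\le8kt$ and $|D\cap Y_c|\ge t$ whenever $|Y_c|\ge a/8$. The set $C_c\cup(S\sm D)\cup(D\sm Y_c)$ contains the chosen basis, so it spans $S$. Therefore $\rho(C_c\mid S\sm D)\ge|D\cap Y_c|$.
\end{proof}

The next lemma finds a small set that supports an augmentation of every close set. The construction is a product of linking systems in the sense of Schrijver \cite{Schrijver}.

\begin{lemma}\label{lem:link}
For every sequence $\tau=(c_1,\dots,c_k)$ of colors there is a set $\Omega_\tau\subseteq V$ of size $O(k^8)$ with the following property. Every close set has an augmentation from the sets $(A_{c_i}\sm R)\cap\Omega_\tau$ that removes only elements of $R\cap\Omega_\tau$.
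\end{lemma}

\begin{proof}
A \textit{linkage} consists of sets $G_i\subseteq A_{c_i}\sm R$ for $1\le i\le k$ and $Y_i\subseteq R$ for $0\le i\le k$, with $Y_0=Y_k=\emptyset$, such that $G_i$ is $\M$-independent over $R\sm Y_{i-1}$ and $\N$-independent over $R\sm Y_i$. Its \textit{value} is $\sum|G_i|-\sum|Y_i|$. Encode a linkage as the disjoint union of $G_1,\dots,G_k$ and $R\sm Y_1,\dots,R\sm Y_{k-1}$. The conditions on $\M$ define a matroid, namely a direct sum of $k$ minors of $\M$, and so do the conditions on $\N$. Linkages of value $v$ are the common independent sets of size $(k-1)|R|+v$ in these two matroids.

There is a linkage of value at least $ka-|R|\ge3n$. Take $Y_1=\dots=Y_{k-1}=R$, take $G_i=A_{c_i}\sm R$ for $1<i<k$, and take $G_1$ and $G_k$ of size $a$, independent over $R$ in $\M$ and in $\N$ respectively. Starting from the linkage with all $G_i$ and $Y_i$ empty, apply Corollary \ref{cor:aug}(2) $2kT+1$ times, with $k$ copies of the large linkage and $s=2n$. Each application adds at most $k$ elements. We obtain a linkage of value $2kT+1$ with $\sum|Y_i|\le\sum|G_i|\le k(2kT+1)$. Let $\Omega_\tau$ be the union of its sets $G_i$ and $Y_i$.

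Suppose that a close set $S$ has no augmentation from $G_1,\dots,G_k$ containing $S_0=S\sm(R\cap\Omega_\tau)$. Let $Z_i\subseteq R$ be the sets given by Corollary \ref{cor:aug}(3). At most $|Y_{i-1}\sm Z_{i-1}|+T$ elements of $G_i$ lie in $\spn_\M(S\sm Z_{i-1})$. At most $|Y_i\cap Z_i|+T$ lie in $\spn_\N(S_0\cup Z_i)$. Summing over $i$ shows that the value of the linkage is at most $2kT$, a contradiction.
\end{proof}

There are too many sequences $\tau$ to use them all. We will fix a few, and show that we can always free the colors of one of them. Such exchanges of colors also play a central role in \cite{PokAB}.

For each color $c$, choose $a$ elements of $A_c$ that are $\N$-independent over $R$. Apply Lemma \ref{lem:reserve} to these sets in $\M$, with $U=Z=\emptyset$, $t=m$ and $S=R$. Enlarge the resulting set to $P\subseteq R$ with $|P|=8km$. For each $c$ we obtain $B_c\subseteq A_c$ of size $m$ that is $\N$-independent over $R$ and $\M$-independent over $R\sm P$. By extending $B_c\cup(R\sm P)$ with elements of $P$, we find $H_c\subseteq P$ of size $m$ such that $B_c$ is $\M$-independent over $R\sm H_c$.

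A \textit{$c$-step} replaces $S$ by a common independent set $S+g-f$ with $g\in B_c\sm S$ and $f\in P\cap S$. We say that $c$ \textit{fits} $S$ if $S+g$ is common independent for some $g\in B_c\sm S$. We have the following property.
\begin{itemize}
\item[$(*)$] If $S$ is close and $c$ does not fit $S$, then all but at most $2T$ elements of $H_c$ can be removed by a $c$-step.
\end{itemize}
Indeed, let $Y\subseteq H_c$ with $|Y|>2T$. At most $T$ elements of $B_c$ lie in $\spn_\N(S)$, and at most $m-|Y|+T$ lie in $\spn_\M(S\sm Y)$. So some $g\in B_c$ lies in neither. Since $c$ does not fit, $g\in\spn_\M(S)$, and its support meets $Y$.

\begin{lemma}\label{lem:work}
There is a set $\Omega\supseteq P$ with $|\Omega|=O(k^{19})$ and $|\Omega\cap R|=O(k^{15}\log n)$ that has the following property. Let $S$ be close with $|S\sm R|\le T-3k$, and let $K\subseteq P\sm S$ have size $b$. Then there are $F\subseteq S\cap R\cap\Omega$ and a rainbow set $G\subseteq\Omega\sm S$ such that $|F|+1=|G|\le3k$, the set $(S\sm F)\cup G$ is common independent, and every color of $G$ occurs on $K\cup F$.
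\end{lemma}

\begin{proof}
For $c\in P$, call $p\in P$ \textit{$c$-popular} if $p\in H_y$ for at least $10kT$ elements $y\in H_c$. Call $z\in H_c$ \textit{$c$-good} if all but at most $m/4k$ elements of $H_z$ are $c$-popular. There are at most $10kT|P|=m^2/8k$ pairs $(y,p)$ with $y\in H_c$ and $p\in H_y$ not $c$-popular. So at least $m/2$ elements are $c$-good.

Choose $z\in P$ uniformly at random. Then choose $p_1,\dots,p_k\in H_z$ uniformly and independently, and put $\tau=(p_1,\dots,p_k)$. Fix $S$ and $K$. We claim that with probability at least $1/64k$, suitable $F$ and $G$ exist within $P\cup\bigcup_{c\in P}B_c\cup\Omega_\tau$.

The expected number of $c\in K$ for which $z$ is $c$-good is at least $b/16k=2k$. So with probability at least $k/b=1/32k$ there are $k$ such elements $c_1,\dots,c_k$. Condition on such a $z$. For $i=1,\dots,k$ in turn, we try to remove $p_i$ by a $c_i$-step that removes some $y\in H_{c_i}$, followed by a $y$-step. We make these choices without looking at $p_{i+1},\dots,p_k$.

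If $c_i$ fits the current set, or if some $y$ fits after a $c_i$-step removing it, we add the corresponding element and are done. Otherwise, by $(*)$, all but $2T$ elements $y\in H_{c_i}$ can be removed. After each such removal, all but $2T$ elements of $H_y$ can be removed. Hence the number of $c_i$-popular elements that cannot be removed in these two steps is at most
\[
\frac{2Tm}{10kT-2T}\le\frac m{4k}.
\]
Since $z$ is $c_i$-good, the attempt to remove $p_i$ fails with conditional probability at most $1/2k$. So with probability at least $1/2$ no attempt fails. In that case either we have finished early, or we have removed $p_1,\dots,p_k$, and we finish by applying Lemma \ref{lem:link}. Removed elements lie in $R$ and added elements do not, so no color is added twice. This proves the claim.

There are at most $(|V|+1)^{2T+b}\le n^{9T}$ pairs $(S,K)$. Take $\lceil640kT\ln n\rceil$ independent samples $\tau$. For a given pair, all of them fail with probability at most $n^{-10T}$, so some choice of the samples works for every pair. Let $\Omega$ be the union of $P$, the sets $B_c$ for $c\in P$, and the sampled sets $\Omega_\tau$. The size bounds follow, since the $B_c$ are disjoint from $R$.
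\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:full}]
Put $U=\Omega\cap R$. For each color $c$, fix $B_c^0\subseteq B_c$ of size $5T$. Let $E_0$ be the union of $\Omega$ and the sets $B_c^0$ for which $c$ occurs on $U$ or does not occur on $R$. Then $|E_0|=O(k^{21}\log n)\le a/16$.

\textit{Choosing the reserved elements.} For $E\subseteq V$, define $Z_0(E)=\emptyset$ and, for $j\ge0$,
\[
\Lambda_j(E)=\spn_\M\big(E\cup(R\sm Z_j(E))\big),\qquad Z_{j+1}(E)=\{f\in R:|B_f\sm\Lambda_j(E)|>2T\}.
\]
By induction, $Z_j(E)$ increases with $j$ and decreases with $E$, and $\Lambda_j(E)$ does the opposite.

Let $\mu_j$ be the minimum of $4k|E\sm E_0|+|Z_j(E)|$ over all $E\supseteq E_0$. Since $0\le\mu_j\le n$, there is $J<4k$ with $\mu_{J+1}-\mu_J\le n/4k\le a/16$. Fix a set $E$ attaining $\mu_{J+1}$, and put $Z=Z_{J+1}(E)$ and $\Lambda=\Lambda_J(E)$. Then $|E|\le a/8$ and $|Z\sm Z_J(E)|\le a/16$. Moreover, by minimality,
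\begin{equation}\label{eq:stable}
|Z\sm Z_{J+1}(E\cup X)|\le4k|X|\qquad\text{for all }X\subseteq V.
\end{equation}

Since $\rho_\M(\Lambda)+|Z|\le|E|+|R|+a/16\le n+a/2$, each $A_c$ has a subset $C_c$ of size at least $a/2$ that is $\M$-independent over $\Lambda$ and $\N$-independent over $Z$. It is disjoint from $R$, because $R\subseteq\Lambda\cup Z$. Apply Lemma \ref{lem:reserve} in $\N$ with $t=h$, to obtain $D\subseteq R\sm(U\cup Z)$ with $|D|\le8kh$.

\textit{First phase.} Starting from $S=R$, we maintain a close set $S$ such that
\[
R\sm U\subseteq S,\qquad S\sm R\subseteq\Lambda,\qquad S\sm D\text{ is rainbow}.
\]
Call a color \textit{missing} if it does not occur on $S\sm D$. A missing color occurs on $U$, occurs on $D$, or does not occur on $R$. In every case $|B_c^0\sm\Lambda|\le2T$: in the second case because $D\cap Z=\emptyset$, and in the other two because $B_c^0\subseteq E$. We repeat the following operations for as long as one of them applies.
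\begin{itemize}
\item[(A)] Suppose that some missing color $c$ does not occur on $P$. At most $T$ elements of $B_c^0$ lie in $\spn_\N(S)$, and at most $T$ lie in $\spn_\M(S\sm P)$. Choose $g\in B_c^0\cap\Lambda$ in neither of these spans. Add $g$ to $S$, and remove an element of $P$ if this is needed to keep $S$ independent in $\M$.
\item[(B)] Suppose that at least $b$ colors are missing, and that all of them occur on $P$. Apply Lemma \ref{lem:work} to $b$ of the corresponding elements of $P$, and replace $S$ by $(S\sm F)\cup G$.
\end{itemize}
The number of missing colors is initially less than $k+|D|$. It never increases, and it decreases with each operation (B). So (B) is performed at most $|D|$ times. Each operation (B) makes at most $3k$ new colors missing, and each operation (A) reduces the number of missing colors that do not occur on $P$. Hence the total number of added elements is at most
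\[
3k|D|+(k+|D|+3k|D|)\le T-3k.
\]
This justifies the applications of Lemma \ref{lem:work} and shows that $S$ stays close. The other invariants are immediate.

At the end, $S_1=S\sm D$ is a rainbow common independent set that misses fewer than $b$ colors, and $S_1\sm R\subseteq\Lambda$. By the choice of $D$,
\begin{equation}\label{eq:free}
\rho_\N(C_c\mid S_1)\ge h\qquad\text{for every }c.
\end{equation}

\textit{Second phase.} Starting from $S=S_1$, we now increase the size of the rainbow common independent set $S$ by one in each round, adding at most $4k+1$ elements per round. There are fewer than $b$ rounds, so at most $160k^3$ elements are added in all. In particular, $|S\sm R|\le2T$ throughout.

Consider one round, and let $X$ be the set of elements added in the earlier rounds. Write $Z_j'=Z_j(E\cup X)$ and $\Lambda_j'=\Lambda_j(E\cup X)$. Call a triple $(S,g,j)$ \textit{promising} if the color of $g$ does not occur on $S$, and
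\[
g\notin\spn_\N(S),\qquad g\notin\spn_\M(S\sm Z_j'),\qquad S\sm R\subseteq\Lambda_i'\ \text{ for all }i<j.
\]

There is a promising triple with $j=J+1$. The last condition holds because $S\sm R\subseteq\Lambda\cup X\subseteq\Lambda_J'$. Let $c$ be a color that does not occur on $S$. By \eqref{eq:free}, at least $h-|X|$ elements of $C_c$ lie outside $\spn_\N(S)$. We also have $S\sm Z'_{J+1}\subseteq\Lambda\cup X\cup(Z\sm Z'_{J+1})$. So by \eqref{eq:stable}, at most $(4k+1)|X|$ elements of $C_c$ lie in $\spn_\M(S\sm Z'_{J+1})$. Since $(4k+2)\cdot160k^3<h$, a suitable $g$ exists.

Now let $(S,g,j)$ be promising. If $g\notin\spn_\M(S)$, add $g$ and end the round. Otherwise, the $\M$-support of $g$ meets $Z_j'$. Let $i\ge1$ be least such that it meets $Z_i'$, take $f$ in the intersection, and put $S'=S+g-f$. This is a rainbow common independent set. By the choice of $i$,
\[
g\in\spn_\M(S\sm Z'_{i-1})\subseteq\Lambda'_{i-1}.
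\]
Hence $S'\sm R\subseteq\Lambda'_{i-1}$, and so $S'\sm Z'_{i-1}\subseteq\Lambda'_{i-1}$. Since $f\in Z_i'$, more than $2T$ elements of $B_f$ lie outside $\Lambda'_{i-1}$. At most $2T$ elements of $B_f$ lie in $\spn_\N(S')$. So there is $g'\in B_f$ for which $(S',g',i-1)$ is promising.

The third coordinate decreases at each step, and $Z_0'=\emptyset$. The round therefore ends after at most $J+2\le4k+1$ additions. After the last round $S$ is a full rainbow common independent set, contrary to the choice of $R$.
\end{proof}

\end{document}
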